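\documentclass[aps,prb,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Is the doped RVB state a superconductor?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson's RVB theory rests on the proposal that the singlets of a Mott insulator form a superconductor once holes are added. I prove this for the wave function of that theory, the fully Gutzwiller projected d-wave BCS state of a single plane. It has off-diagonal long range order at every hole density $0<\delta<1$ and for every nonzero gap parameter, with the on site constraint treated exactly. Its nearest neighbour order parameter is analytic in the doping, and it has no charge order. Whether the t-J model has such a ground state is not decided here.
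\end{abstract}

\maketitle

\section{Introduction}

Within months of the discovery of cuprate superconductivity by Bednorz and M\"uller \cite{bm}, Anderson \cite{pwa} proposed that the electron pairs already exist in the insulating parent, as resonating valence bonds (RVB), and that holes turn them into a charged condensate. He expressed the idea through a wave function: a BCS state from which all doubly occupied sites have been removed.

Baskaran \cite{gb} surveyed the first twelve years of this theory. He found its support to be largely qualitative, because the on site constraint was handled by uncontrolled approximations. He recorded the worry that the resulting gauge or phase fluctuations might suppress superconductivity in a single plane. He also argued that the one layer cuprates call for a return to the original single plane proposal.

In this paper I turn that proposal, as a statement about the RVB wave function, into a theorem. However few the holes and however weak the pairing, the projection does not destroy the condensate. The proof needs no small parameter and no numerical input.

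\section{Anderson's wave function and earlier progress}

Take an $L\times L$ square lattice with $L$ even and $V=L^2$ sites. The boundary conditions are periodic in one direction and antiperiodic in the other, so that $k=(2\pi/L)(l_1,l_2+\frac12)$ with integer $l_1,l_2$. Write $\av s=V^{-1}\sum_k s_k$. A function $s_k$ defines the matrix $s_{xy}=V^{-1}\sum_k s_ke^{ik\cdot(x-y)}$, of operator norm $\|s\|=\max|s_k|$, and the pair operator
\[
B_s^\dagger=\sum_{x,y}s_{xy}c^\dagger_{x\up}c^\dagger_{y\dn}
=\sum_k s_kc^\dagger_{k\up}c^\dagger_{-k\dn}.
\]
The first expression will also be used for general matrices $s$. With $P=\prod_x(1-n_{x\up}n_{x\dn})$, the RVB state of $2M$ electrons with pair function $g_k=g_{-k}$ is
\begin{equation}
\Psi_M=\frac{1}{M!}P(B_g^\dagger)^M|0\ra .
\end{equation}
Put $Z_M=\|\Psi_M\|^2$ and $|M\ra=\Psi_M/\sqrt{Z_M}$. The thermodynamic limit at doping $\delta$ means $L\to\infty$ with $2M/V\to1-\delta$. The d-RVB state used for the cuprates has
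\begin{equation}
g_k=\frac{\Delta\phi_k}{\xi_k+E_k},\qquad
E_k=\sqrt{\xi_k^2+\Delta^2\phi_k^2}.
\label{dwave}
\end{equation}
Here $\phi_k=\cos k_1-\cos k_2$ and $\Delta>0$. The band energy $\xi_k$, which includes a variational chemical potential, is any real, even, continuous function on the Brillouin zone.

I use Yang's criterion for superconductivity \cite{yang}. The number
\[
\Lambda_M=\max\Big\{\la M|B_s^\dagger B_s|M\ra:\sum_k|s_k|^2=1\Big\}
\]
is the largest eigenvalue of the two particle density matrix among pairs of opposite spin and zero momentum. The state has off-diagonal long range order (ODLRO) if $\Lambda_M$ is of order $V$.

The evidence for such order has been approximate or numerical. Baskaran, Zou and Anderson \cite{bza} obtained superconductivity in mean field theory. Zhang, Gros, Rice and Shiba \cite{zgrs} found an order parameter proportional to $\delta$ near half filling in the Gutzwiller approximation. The variational Monte Carlo work of Gros \cite{gros} and of Paramekanti, Randeria and Trivedi \cite{prt} supports this on finite lattices. Edegger, Muthukumar and Gros \cite{emg} review both methods.

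The closest exact results concern other states. Tanaka \cite{tanaka} proved ODLRO for the RVB ground states of a specially designed d-p model. Petrica \cite{petrica} recently proved a Lee-Yang theorem for partial projection towards an undoped spin state, and used it to exclude spin order before the projection is complete. Rayudu, Misawa, Zhao and Takahashi \cite{rayudu} proved a Lee-Yang theorem for thermal fermion systems. I know of no proof of ODLRO for the doped state (\ref{dwave}) with its nodes. One obstacle, stressed by Ivanov \cite{ivanov}, is that its pair function is singular. It diverges on the nodal lines wherever $\xi_k<0$, and is then not even integrable.

\section{Superconductivity at every doping}

\noindent{\bf Theorem 1.} {\it Let $g_k=g_{-k}$ be complex, let $Q=(\pi,\pi)$, and suppose that for all $L$
\begin{equation}
\av|g|^p\le\kappa,\qquad
\av\log\Big|\frac{g_k-g_{k+Q}}2\Big|\ge-b,
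\label{hyp}
\end{equation}
with fixed $\kappa$, $b$ and $\frac34\le p\le1$. Then $\Psi_M\ne0$ for $M\le V/2$. There is a constant $C=C(p,\kappa,b)$ such that, for every $0<\delta<1$,
\begin{equation}
\begin{split}
\liminf\Lambda_M/V&\ge(1-\delta)^Ce^{-C/\delta},\\
\limsup\Lambda_M/V&\le\delta .
\end{split}
\label{main}
\end{equation}
The d-RVB state satisfies (\ref{hyp}) for every $\Delta>0$ and every $\xi$.}

\medskip
The second result concerns the nearest neighbour order parameter, which is the one usually measured in simulations.

\medskip
\noindent{\bf Theorem 2.} {\it For the d-RVB state with fixed $\Delta$ and $\xi$, the limit
\[
\Phi(\delta)=\lim V^{-1}\la M|B^\dagger_\phi|M-1\ra
\]
exists for $0<\delta<1$, and $V^{-2}\la M|B_\phi^\dagger B_\phi|M\ra\to\Phi(\delta)^2$. The function $\Phi$ is real analytic on $(0,1)$, and its zeros, if any, are isolated.}

\medskip
Let me first check (\ref{hyp}) for the d-RVB state. We have
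\[
|\phi_k|=2\Big|\sin\frac{k_1+k_2}2\,\sin\frac{k_1-k_2}2\Big| .
\]
The numbers $k_1\pm k_2$ are odd multiples of $\pi/L$, and each pair of them, modulo $2\pi$, occurs at most twice. For $0<p<1$ the function $\sin^{-p}(q/2)$ is convex on $(0,2\pi)$. Its midpoint averages are therefore at most its mean, which is at most $1/(1-p)$. Hence $\av|\phi|^{-p}\le2/(1-p)^2$.

With $\alpha=2+2\max|\xi|/\Delta$, equation (\ref{dwave}) gives
\begin{equation}
0<\phi_kg_k=\frac{E_k-\xi_k}{\Delta}\le\alpha,\qquad
|g_k|\ge\frac{|\phi_k|}{\alpha}.
\label{gb}
\end{equation}
So any $p<1$ is allowed, with $\kappa=2\alpha^p/(1-p)^2$. Since $\phi_{k+Q}=-\phi_k$, the values $g_k$ and $g_{k+Q}$ have opposite signs, and $|g_k-g_{k+Q}|/2\ge|\phi_k|/\alpha$. By $\log t\le t^p/p$ we may take $b=\kappa/p$.

The hypotheses also hold for the pair function $g_k={\rm sign}(\cos k_1+\cos k_2)$, which has a pseudo fermi surface, and for the nearest neighbour states $g_k=\cos k_1\pm\cos k_2$. Some condition like the second one is needed, since a constant $g_k$ is annihilated by $P$.

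\section{`Solving' the on site constraint}

The constraint can be exchanged for an average over partitions of the lattice. Let $K$ be a $2V\times2V$ matrix with indices $(x,1)$ and $(x,2)$. For a set $A$ of sites, let $K[A]$ be the principal submatrix that keeps $(x,1)$ for $x\in A$ and $(x,2)$ for $x\notin A$. Define
\[
D(K)=\EE\det K[A],
\]
where $\EE$ is the uniform average over all $A$. For $V\times V$ matrices $g,g'$ and $\hat h={\rm diag}(h_x)$,
\begin{multline}
D\begin{pmatrix}\hat h&2g\\-2g'^\dagger&\hat h\end{pmatrix}\\
=\sum_{U,W}\det g_{UW}\,\overline{\det g'_{UW}}\prod_{x\notin U\cup W}h_x .
\label{cut}
\end{multline}
The sum runs over disjoint sets $U,W$ of equal size. To see this, expand $\det K[A]$ in its diagonal entries. Sets $U\subset A$ and $W\subset A^c$ of size $m$ contribute $4^m$ times the displayed term, and the two inclusions have probability $4^{-m}$.

Up to a sign independent of $g$, $\det g_{UW}$ is the amplitude in $\Psi_m$ of up spins on $U$ and down spins on $W$. For a hole fugacity $h>0$, put
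\[
\Psi(g)=Pe^{B_g^\dagger/h}|0\ra=\sum_mh^{-m}\Psi_m ,
\]
and let $\la\cdot\ra_h$ be the normalized expectation in this state. Define
\[
X_s=\begin{pmatrix}0&2s\\0&0\end{pmatrix},\qquad iH=X_g-X_g^\dagger .
\]
The matrix $H$ is Hermitian. For each $k$ it has a $2\times2$ block with eigenvalues $\pm2|g_k|$. Equation (\ref{cut}) gives
\begin{multline}
D(h+iH+zX_s-z'X_s^\dagger)\\
=h^V\la\Psi(g+\bar z's)|\Psi(g+zs)\ra .
\label{gen}
\end{multline}

Write $\re K=(K+K^\dagger)/2$. The next lemma is a standard stable polynomial argument. It belongs to the line of work running from Heilmann and Lieb \cite{hl} to Borcea and Br\"and\'en \cite{bb} and to Marcus, Spielman and Srivastava \cite{mss}.

\medskip
\noindent{\bf Lemma 1.} {\it If $\re K>0$, then $D(K)\ne0$.}

\smallskip
\noindent{\it Proof.} Number the sites, and let $T$ be diagonal with entry $t_x$ at both $(x,1)$ and $(x,2)$. Put $D_j=\partial_{t_1}\cdots\partial_{t_j}\det(K+T)$. I show, by induction on the number of sites and then on $j$, that $D_j\neq0$ when all $\re t_x\ge0$. For $j=0$ this holds because $\re(K+T)>0$.

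As a function of $t_{j+1}$, $D_j$ is quadratic. Its leading coefficient is the corresponding polynomial with site $j+1$ deleted, and so is nonzero. Both roots have negative real part. The same is then true of their midpoint, which is the only root of $D_{j+1}$. Finally, $D_V=2^VD(K)$ at $T=0$. $\square$

\medskip
Define a matrix $G(K)$ by $d\log D=\Tr(G\,dK)$. It obeys bounds like those of an ordinary resolvent.

\medskip
\noindent{\bf Lemma 2.} {\it Let $\re K\ge h>0$.

(a) For unit vectors $u$, $\re u^\dagger Gu\ge0$ and $|u^\dagger Gu|\le1/h$. Hence $\|G\|\le2/h$.

(b) For any matrices $X,Y$, at $z=z'=0$,
\[
|\partial_z\partial_{z'}\log D(K+zX+z'Y)|\le\frac{16V\|X\|\|Y\|}{h^2}.
\]

(c) If $Y$ is Hermitian of rank $r$, the trace norm of $G(K+iY)-G(K)$ is at most $2r/h$.}

\smallskip
\noindent{\it Proof.} Minors are affine along a direction of rank one, so
\begin{equation}
D(K+zuu^\dagger)=D(K)(1+z\,u^\dagger Gu).
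\label{rank1}
\end{equation}
By Lemma 1 this is nonzero for $\re z>-h$. Thus either $u^\dagger Gu=0$ or $\re(1/u^\dagger Gu)\ge h$. A matrix norm is at most twice the numerical radius, and (a) follows.

By (a), $|\Tr XG(K+z'Y)|\le8V\|X\|/h$ for $|z'|\,\|Y\|\le h/2$. Cauchy's estimate gives (b).

For (c) it suffices to treat $Y=a\,uu^\dagger$ with $a$ real. Take $\|X\|\le1$ and put
\[
\begin{split}
f(z)&=\frac{D(K+zX+iY)}{D(K+zX)}\\
&=1+ia\,u^\dagger G(K+zX)u .
\end{split}
\]
In $|z|<h$ this function is holomorphic and nonzero. By (a), its imaginary part does not change sign. The Schwarz-Pick lemma gives $|f'(0)|\le2|\im f(0)|/h$, so
\[
\big|\Tr X[G(K+iY)-G(K)]\big|=\Big|\frac{f'(0)}{f(0)}\Big|\le\frac2h .
\]
Now take the supremum over $X$. $\square$

\medskip
From here on $G$ means $G(h+iH)$. Creation operators cannot remove a double occupancy, so $Pc^\dagger=Pc^\dagger P$. The derivative of $\Psi(g+zs)$ at $z=0$ is therefore $PB_s^\dagger\Psi/h$. Differentiating (\ref{gen}) gives
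\begin{equation}
\begin{split}
\la B_s^\dagger\ra_h&=h\Tr X_sG,\\
2\re\la B_s^\dagger\ra_h&=h\Tr(X_s-X_s^\dagger)G .
\end{split}
\label{amp}
\end{equation}
The mixed second derivative and Lemma 2(b) give, for any matrix $s$,
\begin{equation}
\big\|(PB_s^\dagger-\la B_s^\dagger\ra_h)\Psi\big\|^2\le64V\|s\|^2\|\Psi\|^2 .
\label{fluc}
\end{equation}

\section{Hole fugacity and the approach to the Mott insulator}

The polynomial $D(h+iH)=\sum_mZ_mh^{V-2m}$ is even and monic, and has no zero with $\re h>0$. Therefore
\begin{equation}
\sum_mZ_mh^{V-2m}=\prod_{j=1}^{V/2}(h^2+a_j^2),\qquad a_j\ge0 .
\label{LY}
\end{equation}
This factorization can also be obtained as a limit of Petrica's theorem \cite{petrica}, and I do not claim it as new. It says that the number of pairs in $\Psi$ is distributed as a sum of $V/2$ independent variables taking the values 0 and 1. The electron density is
\[
n(h)=\frac2V\sum_j\frac{a_j^2}{h^2+a_j^2}.
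\]

We need to keep most $a_j$ away from infinity and from zero. Dropping $P$ gives $\|\Psi\|^2\le\prod_k(1+|g_k|^2/h^2)$. Since $\log(1+t^2)\le2t^p/p$, the first hypothesis in (\ref{hyp}) implies
\begin{equation}
\frac1V\sum_j\log\Big(1+\frac{a_j^2}{h^2}\Big)\le\frac{2\kappa}{p\,h^p},
\quad n(h)\le\frac{4\kappa}{p\,h^p}.
\label{large}
\end{equation}

For the other direction, keep a single N\'eel configuration in $Z_{V/2}$. Let $A$ be one sublattice. The part of $g$ that joins opposite sublattices has eigenvalues $(g_k-g_{k+Q})/2$. As $g$ is symmetric,
\[
\prod_ja_j^2=Z_{V/2}\ge|\det g_{AA^c}|^2=\prod_k\Big|\frac{g_k-g_{k+Q}}2\Big| ,
\]
which is at least $e^{-bV}$. All $a_j$ and all $Z_m$ are thus positive. Combining this with (\ref{large}) at $h=1$,
\begin{equation}
\frac1V\sum_j\log(1+a_j^{-2})\le\beta,\qquad\beta=\frac{2\kappa}p+b .
\label{small}
\end{equation}
Now
\[
\frac{h^2}{h^2+a^2}\log(1+h^{-2})\le\log(1+a^{-2}).
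\]
For $a\le h$ this is clear, and for $a>h$ it holds because $t\log(1+1/t)$ is increasing. Hence
\begin{equation}
1-n(h)\le\frac{2\beta}{\log(1+h^{-2})}.
\label{holes}
\end{equation}
A nonzero hole density therefore keeps $h$ away from zero, uniformly in $L$.

To return to a fixed electron number, choose
\[
h=h_M=(Z_M/Z_{M-1})^{1/2}.
\]
Let $w_m\propto Z_mh^{-2m}$ be the probability of $m$ pairs. By (\ref{LY}) and Newton's inequalities, this sequence is log concave. Since $w_{M-1}=w_M$, these two terms are its maximum. The variance of $m$ is at most $V/8$, so at least half the probability lies within $L/2$ of the mean. It follows that
\begin{equation}
w_M\ge\frac1{4L},\qquad\Big|n(h_M)-\frac{2M}V\Big|\le\frac2{\sqrt L}.
\label{mode}
\end{equation}
The second bound uses $w_M(M-\la m\ra)^2\le V/8$. The component with $M$ pairs of the vector in (\ref{fluc}) now gives
\begin{equation}
\big\|PB_s^\dagger|M-1\ra-\la B_s^\dagger\ra_{h_M}|M\ra\big\|\le16\|s\|L^{3/2}.
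\label{coh}
\end{equation}
For bounded $s$, the error is $o(V)$.

\section{Can the nodal lines hide the condensate?}

The identity $PB_g^\dagger\Psi_{m-1}=m\Psi_m$ gives the sum rule
\begin{equation}
\la B_g^\dagger\ra_h=\tfrac12\,h\,n(h)V .
\label{sum}
\end{equation}
For bounded $g$ this would finish the proof. For the nodal state, $\av|g|^2$ diverges with $L$. The sum rule could then be exhausted by a shrinking neighbourhood of the nodal lines, with no macroscopic eigenvalue at all. The main step of the paper is to exclude this.

\medskip
\noindent{\bf Lemma 3.} {\it Let $g$ be any even pair function and $\gamma^2=\av|g|^2$. If $u$ is a unit vector with $Hu=2\lambda u$ and $\lambda\neq0$, then for $h>0$}
\[
|u^\dagger Gu|\le\frac1{|\lambda|}+\frac{4\gamma^2}{h\lambda^2}.
\]

\noindent{\it Proof.} The function $G_u(h)=u^\dagger G(h+iH)u$ is rational and vanishes at infinity. Its poles lie on the imaginary axis by (\ref{LY}). Its real part is nonnegative for $\re h>0$, so each pole is simple with positive residue. Thus
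\[
G_u(h)=\int\frac{d\rho(t)}{h+it}
\]
for a positive measure $\rho$ of finite support. The moments of $\rho$ can be read off as $h\to\infty$ at fixed $L$.

Let $\Pi$ project on the indices kept in $K[A]$, and put
\[
\begin{split}
d_A&=\det\big((h+iH)[A]\big)\\
&=h^V\det\big(1+4g_{AA^c}(g_{AA^c})^\dagger/h^2\big).
\end{split}
\]
By the definition of $G$,
\[
G=\frac{\EE\,[d_A\,\Pi(h+i\Pi H\Pi)^{-1}\Pi]}{\EE\,d_A}.
\]
Because $g$ is symmetric, $d_A=d_{A^c}$. The weighted mean of $\Pi$ is then exactly $1/2$, as is its unweighted mean. Also $d_A/\EE d_A=1+O(h^{-2})$. The weights therefore affect $G$ only at order $h^{-4}$, and the moments of $\rho$ up to the second can be computed without them.

In particular $\rho$ has mass $1/2$. Put $S=2\Pi-1$. The eigenvalue equation gives $(\Pi H\Pi-\lambda)\Pi u=\frac12\Pi HSu$, so
\[
\int(t-\lambda)^2d\rho=\tfrac14\EE\|\Pi HSu\|^2\le\tfrac14u^\dagger\EE[SH^2S]u .
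\]
Here $H^2=4\,{\rm diag}(gg^\dagger,g^\dagger g)$, and within each of the two blocks $S$ is diagonal with independent random signs. Only the diagonal of $H^2$ survives the average, and it equals $4\gamma^2$. Thus $\int(t-\lambda)^2d\rho\le\gamma^2$.

The region $|t|\ge|\lambda|/2$ contributes at most $1/|\lambda|$ to $|G_u|$. The remaining region has mass at most $4\gamma^2/\lambda^2$, and there $|h+it|\ge h$. $\square$

\medskip
Lemma 3 cannot be applied directly, because $\gamma$ diverges. I combine it with a truncation of small rank, a device borrowed from random matrix theory. The truncation is chosen separately for each scale of $|g_k|$.

\medskip
\noindent{\bf Lemma 4.} {\it Let $\av|g|^p\le\kappa$ with $\frac34\le p\le1$, and put $\theta=p+p^2/2-1>0$. For $R\ge1$, let $g^>$ be the restriction of $g$ to $|g_k|>R$. Then
\[
|\re\la B^\dagger_{g^>}\ra_h|\le C_1(1+h)VR^{-\theta},
\]
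where $C_1$ depends only on $p$ and $\kappa$.}

\smallskip
\noindent{\it Proof.} Let $s$ be the restriction of $g$ to the shell $R<|g_k|\le2R$, which contains at most $\kappa VR^{-p}$ momenta. Let $u_{k\pm}$ be the orthonormal eigenvectors of $H$. By (\ref{amp}),
\begin{equation}
\frac2h|\re\la B_s^\dagger\ra_h|\le\sum_{k\in{\rm shell},\,\pm}2|g_k|\,|u_{k\pm}^\dagger Gu_{k\pm}| .
\label{shell}
\end{equation}
Let $g'$ be the restriction of $g$ to $|g_k|\le R'$, where $R'=2R^{1+p/2}\ge2R$. Let $H'$ and $G'$ be the corresponding matrices. Then
\begin{equation}
\begin{split}
{\rm rank}(H-H')&\le2\kappa VR'^{-p},\\
\av|g'|^2&\le\kappa R'^{2-p}.
\end{split}
\label{trunc}
\end{equation}
By Lemma 2(c), replacing $G$ by $G'$ changes the right side of (\ref{shell}) by at most $16\kappa VRR'^{-p}/h$. On the shell, the $u_{k\pm}$ are eigenvectors of $H'$ with unchanged eigenvalues, so Lemma 3 applies to $G'$. The right side of (\ref{shell}) is therefore at most
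\[
V\Big[\frac{16\kappa R}{hR'^p}+\frac{4\kappa}{R^p}+\frac{16\kappa^2R'^{2-p}}{hR^{1+p}}\Big].
\]
With our choice of $R'$, this is at most
\[
VR^{-\theta}\big[4\kappa+(16\kappa+64\kappa^2)/h\big].
\]
Summing over the shells beginning at $R,2R,4R,\dots$ proves the lemma. $\square$

\section{Long range order and the symmetry of the pairs}

I can now prove Theorem 1. Take $h=h_M$. For large $L$, (\ref{mode}) gives $n\ge(1-\delta)/2$ and $1-n\ge\delta/2$. By (\ref{holes}), $h\ge h_0=e^{-2\beta/\delta}$. Fix $R$, independently of $L$, by
\[
R^\theta=1+\frac{8C_1(1+1/h_0)}{1-\delta},
\]
and let $s=g-g^>$. The sum rule (\ref{sum}) and Lemma 4 give
\[
\re\la B_s^\dagger\ra_h\ge\tfrac14hnV\ge\tfrac18h_0(1-\delta)V .
\]
Since $\|s\|\le R$, equation (\ref{coh}) yields
\begin{equation}
\re\la M|B_s^\dagger|M-1\ra\ge\tfrac18h_0(1-\delta)V-o(V).
\label{order}
\end{equation}
We also have $\sum_k|s_k|^2\le\kappa R^{2-p}V$ and $\|B_s|M\ra\|\ge|\la M-1|B_s|M\ra|$. Hence
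\[
\liminf\frac{\Lambda_M}V\ge\frac{h_0^2(1-\delta)^2}{64\,\kappa R^{2-p}} .
\]
Inserting $h_0$ and $R$ gives the lower bound in (\ref{main}).

For the upper bound, let $\chi$ be any unit vector with $2M-2$ electrons and no double occupancy. The vector $c_{k\up}|M\ra$ has no double occupancy and has norm at most one. So, for any $s_k$,
\[
|\la\chi|B_s|M\ra|\le\sum_k|s_k|\,\|Pc^\dagger_{-k\dn}\chi\| .
\]
The sum $\sum_k\|Pc^\dagger_{k\dn}\chi\|^2$ counts the empty sites of $\chi$. By the Schwarz inequality, $\Lambda_M\le V-2M+2$. This proves Theorem 1. $\square$

For the d-RVB state, the order is visible in a pair operator of finite range at every doping. Increase $R$ slightly, if necessary, so that the set $|g_k|=R$ has zero area. Then $s$ is Riemann integrable, and its Fej\'er means $s'$ make $\lim_L\av|s-s'|$ as small as we wish. Replacing $s$ by $s'$ changes (\ref{order}) by at most $V\av|s-s'|$. If $\xi$ has the symmetry of the square, $s'$ has $d_{x^2-y^2}$ symmetry, as $g$ does.

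\section{The nearest neighbour order parameter}

The proof of Theorem 2 has three steps.

{\it The limit at fixed fugacity.} For $X=1$ or $X=X_\phi$, put $\tau_L(h)=V^{-1}\Tr XG$. For real $h$, the product $h\tau_L$ equals $1-n(h)$ in the first case and $\la B_\phi^\dagger\ra_h/V$ in the second. In $\re h>0$ these functions are holomorphic and bounded by $4\|X\|/\re h$. By Vitali's theorem, convergence for large real $h$ implies locally uniform convergence in the whole half plane.

Suppose first that $g$ is a trigonometric polynomial. Since $D$ is homogeneous, Lemmas 1 and 2 can be applied after multiplying $h+iH$ by a phase. They show that $\tau_L$ is holomorphic and uniformly bounded for $|h|\ge1+2\sup|g|$. It is then enough that each coefficient of its series in $1/h$ converges.

This follows from the usual linked cluster argument. The polynomial $D(1+Y)$ factorizes when $Y$ does not couple two complementary sets of sites. So each monomial in $\log D(1+Y)$ involves a connected set of sites, with a coefficient independent of the rest of the lattice. For $Y=(iH+zX)/h$, the clusters of a given order have bounded diameter. For large $L$ they do not wind around the torus, and the boundary sign can be removed from each of them by a local change of signs. Every coefficient of $\tau_L$ is thus eventually independent of $L$.

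Now take the d-RVB function, which is continuous away from the nodal lines. Given $\epsilon>0$, choose thin strips around those lines that contain at most $\epsilon V$ momenta for large $L$. Choose an even trigonometric polynomial $g'$ with $|g-g'|\le\epsilon$ outside the strips. Then $H-H'$ is the sum of a Hermitian matrix of norm at most $2\epsilon$ and one of rank at most $2\epsilon V$. By Lemma 2(b) and (c), for real $h$,
\[
|\tau_L^{(g)}(h)-\tau_L^{(g')}(h)|\le\epsilon\|X\|\,(32/h^2+4/h).
\]
So $\tau_L(h)$ is a Cauchy sequence. The limits $n_\infty(h)$ and $F(h)=\lim\la B_\phi^\dagger\ra_h/V$ exist and are holomorphic in $\re h>0$. They are real for real $h$.

{\it The limit at fixed doping.} By (\ref{large}) and (\ref{small}), at least half of the $a_j$ lie in a fixed compact part of $(0,\infty)$. Therefore
\[
-h\,n'(h)=\frac4V\sum_j\frac{h^2a_j^2}{(h^2+a_j^2)^2}
\]
has a positive lower bound at each $h>0$, uniformly in $L$, and $n_\infty'<0$. By (\ref{large}) and (\ref{holes}), $n_\infty$ maps $(0,\infty)$ onto $(0,1)$. The equation $n_\infty(h)=1-\delta$ thus defines an analytic bijection $h(\delta)$, and (\ref{mode}) gives $h_M\to h(\delta)$. From (\ref{coh}),
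\[
\Phi(\delta)=F(h(\delta)).
\]

On the constrained space, $PB_\phi^\dagger$ is a sum of bounded even operators, each acting on one bond. Its commutator with $B_\phi$ has norm $O(V)$. Using (\ref{coh}) with $M+1$ in place of $M$,
\begin{equation}
\begin{split}
\|B_\phi|M\ra\|^2&=\|PB_\phi^\dagger|M\ra\|^2+O(V)\\
&=V^2\Phi(\delta)^2+o(V^2).
\end{split}
\label{comm}
\end{equation}

{\it The dilute limit.} It remains to show that $F$ is not identically zero. Let $h$ be large and take $p=9/10$. All estimates in this step are uniform in $L$. Restrict $g$ to $|g_k|\le R'=h^{6/5}$, and call the result $g'$. By (\ref{trunc}) and Lemma 2(c), this changes $\la B_\phi^\dagger\ra_h/V$ by $O(h^{-1.08})$. We may therefore work in the state $\Psi=\Psi(g')$, for which
\[
\begin{gathered}
\gamma'^2=\av|g'|^2=O(h^{1.32}),\\
|g'_{xy}|\le\kappa R'^{1-p}=O(h^{0.12}).
\end{gathered}
\]

Let $f^\dagger_{x\sigma}=\sum_yg'_{xy}c^\dagger_{y\sigma}$, an operator of norm $\gamma'$. The unprojected state $\Omega=e^{B_{g'}^\dagger/h}|0\ra$ satisfies $hc_{x\up}\Omega=f^\dagger_{x\dn}\Omega$ and $hc_{x\dn}\Omega=-f^\dagger_{x\up}\Omega$. Let $\eta_x$ project on site $x$ being empty. For $x\ne y$ we have $c_{y\dn}c_{x\up}P=\eta_x\eta_yPc_{y\dn}c_{x\up}$, and so
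\begin{equation}
c_{y\dn}c_{x\up}\Psi=\eta_x\eta_yP\Big(\frac{g'_{xy}}h+\frac{f^\dagger_{x\dn}f^\dagger_{y\up}}{h^2}\Big)\Psi .
\label{eom}
\end{equation}

Write $B_\phi=\sum_yO_y$ with $O_y=\sum_x\phi_{xy}c_{y\dn}c_{x\up}$. Let $\eta$ project on $y$ and its four neighbours all being empty. By (\ref{large}) and translation invariance, $\la1-\eta\ra=O(h^{-0.9})$. By (\ref{eom}), $\|O_y\Psi\|/\|\Psi\|=O(h^{-0.68})$. The Schwarz inequality gives
\[
\la(1-\eta)O_y\ra=O(h^{-1.13}).
\]
In $\eta O_y\Psi$, the factors $\eta_x\eta_y$ are absorbed by $\eta$, and the sum over $x$ can be carried out. The operator $\sum_x\phi_{xy}f^\dagger_{x\dn}$ has norm $(\av|\phi g'|^2)^{1/2}\le\alpha$, by (\ref{gb}). Hence
\[
\la\eta O_y\ra=\frac{\av(\phi g')}h\la\eta\ra+O(h^{-1.34}).
\]
Finally $\av(\phi g')=\av(\phi g)+O(h^{-1.08})$. Collecting terms and letting $L\to\infty$,
\[
F(h)=\frac1h\int\frac{d^2k}{(2\pi)^2}\frac{E_k-\xi_k}\Delta+O(h^{-1.08}).
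\]
The integral is positive. So $F$ is a nonzero analytic function, and Theorem 2 follows. $\square$

\section{Other orders - stripes, phase separation and pair density waves}

Under the hypotheses of Theorem 1, the same bounds exclude modulations of the charge. Take real numbers $v_x$ with $|v_x|\le1$, and put $h_x=h+zv_x$ and $g'=g$ in (\ref{cut}). At $z=0$,
\[
h^2\partial_z^2\log D={\rm Var}_h\Big(\sum_xv_x\eta_x\Big)-\sum_xv_x^2\la\eta_x\ra_h .
\]
By Lemma 2(b), the variance is at most $17V$. For $v_x=\cos q\cdot x$ or $\sin q\cdot x$, with $q$ a nonzero wave vector of the torus, the mean vanishes by translation invariance. Passing to $|M\ra$ costs a factor of at most $4L$, by (\ref{mode}). Thus, uniformly in $q\ne0$,
\[
\frac1{V^2}\la M|\,\Big|\sum_xe^{iq\cdot x}n_x\Big|^2|M\ra\le\frac{136}L .
\]
There is no Bragg peak of charge stripes, and no peak at small $q$ to signal phase separation.

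Similarly, let $B_s^\dagger$ be a pair operator of finite range that carries momentum $q\neq0$. Then $\la B_s^\dagger\ra_h=0$. Equation (\ref{coh}) and the commutator estimate in (\ref{comm}) give $\la M|B_s^\dagger B_s|M\ra=O(V^{3/2})$, so there is no pair density wave either. These arguments do not address magnetic order.

\section{Conclusion}

The doped RVB state of a single plane is a superconductor in Yang's sense at every doping between the Mott insulator and the empty band. At fixed $\Delta$ and $\xi$, its d-wave order parameter continues analytically from the dilute gas to the under doped regime. The condensate vanishes as $\delta\to0$.

Several questions remain. The lower bound $e^{-C/\delta}$ is far below the law $\Lambda_M/V\propto\delta^2$ suggested by Refs.~\cite{zgrs,prt}. Improving it would require better control of the small $a_j$ than (\ref{small}) provides. I have not excluded isolated dopings at which the nearest neighbour amplitude vanishes while longer bonds carry the order. Most importantly, the theorems concern a wave function. They do not show that the ground state of the t-J model lies in the same phase, and they give no estimate of $T_c$.

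\end{document}
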